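\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Small ball constant of the Brownian sheet]{The small ball constant and Chung's law of iterated logarithm for the two-parameter Brownian sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Brownian sheet, small ball constant, Dirichlet eigenvalues, bivariate empirical process}
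\subjclass{Primary 60G15, 60G60; Secondary 60F15, 62G30}

\begin{abstract}
The small ball constant of the two-parameter Brownian sheet in the uniform norm is shown to exist. It is expressed through Dirichlet eigenvalues, and an error term and numerical bounds are given. The same constant governs Chung's law for the sheet and for the bivariate Kolmogorov--Smirnov statistic of every distribution with a density. Existence of the constant is also proven for fractional Brownian sheets with equal Hurst indices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a random function and let $\Vert X\Vert$ be its uniform norm. The small ball problem for $X$ concerns the growth of
\[
\varphi_X(\eps):=-\log\Prob\left(\Vert X\Vert\le\eps\right)
\]
as $\eps\to0$, and it has two stages. The first is to find $\alpha$ and $\beta$ such that $\varphi_X(\eps)$ has order $\eps^{-\alpha}|\log\eps|^{\beta}$. The second is to decide whether the \emph{small ball constant}
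\begin{equation}\label{e.constant}
\lim_{\eps\to0}\eps^{\alpha}|\log\eps|^{-\beta}\varphi_X(\eps)
\end{equation}
exists, and to describe it. The order determines the normalization in Chung's law of the iterated logarithm, and the constant determines the value of the lower limit. A general reference is \cite{LiShao}.

For a real Brownian motion $\alpha=2$, $\beta=0$ and the constant is $\pi^2/8$. This accounts for the value $\pi/\sqrt8$ in Chung's theorem \cite{Chung}, and also in Mogul'skii's theorem \cite{Mogulskii} that
\begin{equation}\label{e.mogulskii}
\liminf_{n\to\infty}\sqrt{n\log\log n}\,\Vert F_n-F\Vert=\frac{\pi}{\sqrt8}\quad\text{a.s.}
\end{equation}
for the empirical distribution functions $F_n$ of a continuous distribution $F$ on the line. For fractional Brownian motion, the existence of \eqref{e.constant} is due to Li and Linde \cite{LiLinde} and to Shao \cite{Shao}. For recent work on other one-parameter Gaussian processes see \cite{TongWangYang, Zhang}.

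For the Brownian sheet $W$ on $[0,1]^2$, Cs\'aki \cite{Csaki} found the logarithmic asymptotics in the $L^2$-norm. In the uniform norm it is known that
\begin{equation}\label{e.talagrand}
C^{-1}\eps^{-2}|\log\eps|^3\le\varphi_W(\eps)\le C\eps^{-2}|\log\eps|^3
\end{equation}
for small $\eps$. The upper bound is due to Lifshits and Tsirelson \cite{LifshitsTsirelson} and to Bass \cite{Bass}. The lower bound is Talagrand's theorem \cite{Talagrand}, see also \cite{Temlyakov}. Belinsky and Linde \cite{BelinskyLinde} extended \eqref{e.talagrand} to fractional sheets. All these results leave a constant factor undetermined, and to our knowledge the existence of \eqref{e.constant} for the two-parameter sheet has remained open.

In this paper we prove that the limit exists. Theorem \ref{t.main} states that
\[
\varphi_W(\eps)\sim\kappa\,\eps^{-2}|\log\eps|^3,\qquad \kappa=8\inf_{N\ge2}\frac{\lambda_N}{(\log N)^3},
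\]
where $\lambda_N$ is the lowest Dirichlet eigenvalue of an explicit parallelepiped in $\R^{N-1}$, and it gives an error term. We do not have a closed form for $\kappa$. Theorem \ref{t.bounds} places it between two explicit expressions in $\lambda_N$ which converge to it, and shows that $0.017<\kappa<2/\pi^2$. We then identify the constant in Chung's law for the sheet and extend \eqref{e.mogulskii} to the plane. The bivariate Kolmogorov--Smirnov statistic is not distribution-free \cite{Simpson}, but its Chung constant turns out to be the same for all distributions with a density.

A related argument appears in the work of Carfagnini and Gordina \cite{CG} on the hypoelliptic Brownian motion in the Heisenberg group, where a small ball constant is studied without being computed. In \cite[Proposition 4.3]{CG} the radius of the ball is shared between two components of the process. Each component is a Euclidean Brownian motion up to a change of time, so the cost of confining it is a Dirichlet eigenvalue. This gives an upper bound for the constant. We share the radius among a number of components of order $|\log\eps|$, one for each scale in the second variable, and each is made of Brownian motions in $\R^{N-1}$. The main point is that for the sheet the resulting bound becomes exact after optimizing over $N$. As in \cite{CG}, we also link small deviations to Chung's law through scaling and independent increments, although here Chung's law is the consequence.

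Several ideas are borrowed. Multiscale decompositions already underlie the upper bound in \eqref{e.talagrand}. Our components are dependent, and we combine them by Royen's Gaussian correlation inequality \cite{Royen}; correlation inequalities were brought to bear on small ball constants in \cite{Li, Shao}. To bound $\lambda_N$ from below we add up gains in oscillation over nested intervals, as Schmidt \cite{Schmidt} did in discrepancy theory. This yields the error term and, along the way, another proof of Talagrand's bound. In particular we do not use \eqref{e.talagrand}.

Section \ref{sec.2} introduces the random fields and the eigenvalue problems. The results are stated in Section \ref{sec.3}. In Section \ref{sec.4} we compare small ball probabilities with eigenvalues and estimate the latter. The theorems are proven in Section \ref{sec.5}.

\section{The Brownian sheet and two eigenvalue problems}\label{sec.2}

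\subsection{Brownian sheets}
The Brownian sheet is the continuous centered Gaussian field $W$ on $[0,\infty)^2$ with covariance $(s\wedge s')(t\wedge t')$. We write $\Vert W\Vert$ for the maximum of $|W|$ on $[0,1]^2$. The maximum on $[0,a]\times[0,b]$ has the law of $\sqrt{ab}\,\Vert W\Vert$.

\begin{definition}
Let $\mu$ be a finite Borel measure on $\R^2$, and let $W_\mu(\cdot)$ be the centered Gaussian white noise with $\E W_\mu(A)W_\mu(A')=\mu(A\cap A')$. The \emph{sheet with control measure} $\mu$ is
\[
W_\mu(s,t):=W_\mu\left((-\infty,s]\times(-\infty,t]\right).
\]
If $\mu$ is a probability measure with distribution function $F$, the \emph{pinned sheet} is $B_\mu(s,t):=W_\mu(s,t)-F(s,t)W_\mu(\R^2)$.
\end{definition}

For these fields $\Vert\cdot\Vert$ is the supremum over $\Q^2$. By right continuity in $L^2$, adding countably many points to $\Q^2$ a.s. does not change it. Doob's inequality, applied in each variable in turn, gives
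\begin{equation}\label{e.doob}
\E\Vert W_\mu\Vert^2\le16\,\mu(\R^2).
\end{equation}

\subsection{Gaussian inequalities}
Let $\gamma$ be a centered Gaussian measure on $\R^d$, and let $A,A'$ be closed, convex and symmetric about the origin. Anderson's inequality \cite{Anderson} and the Gaussian correlation inequality \cite{Royen} state that
\[
\gamma(A+x)\le\gamma(A)\quad(x\in\R^d),\qquad\gamma(A\cap A')\ge\gamma(A)\gamma(A').
\]
By monotone limits both apply to suprema of countable Gaussian families. In particular, for jointly Gaussian centered fields $X$ and $Y$,
\begin{equation}\label{e.sum}
\varphi_{X+Y}(\eps+\eps')\le\varphi_X(\eps)+\varphi_Y(\eps').
\end{equation}

\begin{notation}
Throughout the paper $L:=\log(1/\eps)$. We denote by $\kappa_-(X)$ and $\kappa_+(X)$ the lower and upper limits of $\eps^2L^{-3}\varphi_X(\eps)$ as $\eps\to0$.
\end{notation}

Taking $\eps'=\delta\eps$ in \eqref{e.sum} we get, as in \cite{Li},
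\begin{equation}\label{e.perturb}
(1+\delta)^{-2}\kappa_\pm(X+Y)\le\kappa_\pm(X)+\delta^{-2}\kappa_+(Y),\qquad\delta>0.
\end{equation}
Hence $\kappa_\pm(X+Y)=\kappa_\pm(X)$ whenever $\kappa_+(Y)=0$.

\subsection{Eigenvalues}
For an integer $N\ge2$ put
\[
S^N_0(x):=0,\qquad S^N_j(x):=\frac{x_1+\dots+x_j}{\sqrt N},\quad 1\le j\le N-1.
\]
Each $S_j^N$ is $1$-Lipschitz.

\begin{notation}[Dirichlet eigenvalues]
Let
\[
D_N:=\left\{x\in\R^{N-1}:|S_j^N(x)|<1\text{ for }1\le j\le N-1\right\},
\]
and let $\lambda_N$ be the lowest Dirichlet eigenvalue of $-\frac12\Delta$ in $D_N$, that is,
\[
\lambda_N:=\inf\left\{\frac12\int|\nabla f|^2:f\in C_c^\infty(D_N),\ \int f^2=1\right\}.
\]
\end{notation}

The infimum is unchanged if we translate $D_N$, if we replace it by a cylinder with one more free coordinate, or if we allow compactly supported Lipschitz functions vanishing outside the domain. A dilation of the domain by $R$ divides it by $R^2$.

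We also need a cyclic version of this problem, in which a potential takes the place of the boundary.

\begin{notation}
For $M\ge2$ let $\Pi_M:=\{y\in\R^M:y_1+\dots+y_M=0\}$, with its Euclidean structure. The function
\[
V(y):=\frac12\Big(\max_{0\le j<M}S_j^M(y)-\min_{0\le j<M}S_j^M(y)\Big)
\]
is a norm on $\Pi_M$. We denote by $\Lambda_M$ the lowest eigenvalue of $-\frac12\Delta+V$ in $L^2(\Pi_M)$.
\end{notation}

\section{Main results}\label{sec.3}

\begin{notation}
Set
\[
\kappa:=8\inf_{N\ge2}\frac{\lambda_N}{(\log N)^3},\qquad
\psi(T):=\frac{(\log\log\log T)^{3/2}}{(\log\log T)^{1/2}},\qquad
W_T^\ast:=\max_{[0,T]^2}|W|.
\]
\end{notation}

\begin{theorem}[Small deviation principle]\label{t.main}
The constant $\kappa$ is positive, and as $\eps\to0$
\[
-\log\Prob\left(\Vert W\Vert\le\eps\right)=\kappa\,\frac{L^3}{\eps^2}\left(1+O\Big(\frac{\log L}{L}\Big)\right).
\]
\end{theorem}

\begin{theorem}[Bounds on the constant]\label{t.bounds}
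We have $8\lambda_N/(\log N)^3\to\kappa$ as $N\to\infty$. For all integers $N,k\ge2$,
\begin{equation}\label{e.twosided}
\Big(1-\frac1k\Big)^{1/3}\,\frac{\lambda_N^{1/3}-4}{\log(kN)}\le\frac{\kappa^{1/3}}{2}\le\frac{\lambda_N^{1/3}}{\log N}.
\end{equation}
Moreover, $0.017<\kappa<2/\pi^2=0.2026\ldots$
\end{theorem}

\begin{remark}
The value $2/\pi^2$ is what a natural Gaussian trial function gives to first order, so one might expect it to equal $\kappa$. The inequality is strict because $\kappa$ is an infimum over $N$: a second-order gain for a single $N$ is repeated at every scale.
\end{remark}

Next we show that no control measure of unit mass has a larger constant than the uniform one, and that all those with a density share it.

\begin{theorem}[General control measures]\label{t.general}
Let $\mu$ be a probability measure on $\R^2$ whose absolutely continuous part has mass $m$, and let $X$ be $W_\mu$ or $B_\mu$. Then
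\[
m\kappa\le\kappa_-(X)\le\kappa_+(X)\le\kappa.
\]
In particular, if $\mu$ has a density, then $\varphi_X(\eps)\sim\kappa\eps^{-2}L^3$.
\end{theorem}

\begin{remark}
The last conclusion needs some assumption on $\mu$. For the uniform law on the diagonal of the unit square, $\Vert W_\mu\Vert$ is the uniform norm of a Brownian motion, and $\kappa_+(W_\mu)=0$. On the other hand, the Kiefer field $W(s,t)-sW(1,t)$ and the Brownian pillow differ from $W$ by fields with $\varphi(\eps)=O(\eps^{-2})$, so by \eqref{e.perturb} their constant is again $\kappa$.
\end{remark}

\begin{theorem}[Chung's law of iterated logarithm]\label{t.chung}
Let $c:=\sqrt{\kappa/8}$. Then
\begin{equation}\label{e.chung.sheet}
\liminf_{T\to\infty}\frac{W_T^\ast}{T\psi(T)}=c\quad\text{a.s.}
\end{equation}
Let $F$ be the distribution function of any probability density on $\R^2$, and let $F_n$ be the empirical distribution function of the first $n$ terms of an i.i.d. sequence with this density. Then
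\begin{equation}\label{e.chung.emp}
\liminf_{n\to\infty}\frac{\sqrt n\,\Vert F_n-F\Vert}{\psi(n)}=c\quad\text{a.s.}
\end{equation}
\end{theorem}

Finally, for $H\in(0,1)$ let $W^H$ be the fractional Brownian sheet. This is the continuous centered Gaussian field on $[0,\infty)^2$ with covariance $R_H(s,s')R_H(t,t')$, where $R_H(s,s')=\frac12(s^{2H}+s'^{2H}-|s-s'|^{2H})$. Its norm is again taken over $[0,1]^2$.

\begin{theorem}[Fractional sheets]\label{t.fractional}
For every $H\in(0,1)$ the limit
\[
\lim_{\eps\to0}-\eps^{1/H}L^{-1-1/H}\log\Prob\left(\Vert W^H\Vert\le\eps\right)
\]
exists in $(0,\infty)$.
\end{theorem}

\section{Preliminary estimates}\label{sec.4}

\subsection{Small ball probabilities and eigenvalues}
We begin by observing the sheet on $N-1$ horizontal lines.

\begin{proposition}\label{p.lower}
For all $N\ge2$ and $\eps>0$,
\[
\varphi_W(\eps)\ge\lambda_N\left(\eps^{-2}-N/\pi\right).
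\]
\end{proposition}

\begin{proof}
The processes
\[
b_j(s):=\sqrt N\left(W\big(s,\tfrac jN\big)-W\big(s,\tfrac{j-1}N\big)\right),\qquad 1\le j\le N-1,
\]
form a standard Brownian motion $b$ in $\R^{N-1}$, and $S_j^N(b(s))=W(s,j/N)$. Let $\tau$ be its exit time from $D_N$. By scaling, $\Prob(\Vert W\Vert<\eps)\le\Prob(\tau>\eps^{-2})$.

Put $t_0:=N/\pi$ and let $T\ge t_0$. The density of the killed motion at time $t_0$ is bounded by the Gaussian density, whose $L^2$-norm is
\[
(4\pi t_0)^{-(N-1)/4}=(4N)^{-(N-1)/4}.
\]
The function $x\mapsto\Prob_x(\tau>T-t_0)$ has norm at most $e^{-\lambda_N(T-t_0)}|D_N|^{1/2}$ in $L^2(D_N)$, and $|D_N|=(4N)^{(N-1)/2}$. The Markov property and the Cauchy--Schwarz inequality give $\Prob(\tau>T)\le e^{-\lambda_N(T-t_0)}$. This bound is trivial for $T<t_0$. Apply it with radii decreasing to $\eps$.
\end{proof}

In the opposite direction we need a bound that does not depend on the clocks of the individual coordinates. The inequality \eqref{e.DV} in its proof is of Donsker--Varadhan type \cite{DonskerVaradhan}.

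\begin{lemma}\label{l.survival}
Let $Z_1,\dots,Z_p$ be independent centered Gaussian vectors in $\R^{N-1}$ whose covariance matrices add up to $T$ times the identity. Then
\[
\Prob\left(Z_1+\dots+Z_i\in\overline{D_N}\text{ for all }i\le p\right)\ge e^{-\lambda_NT}.
\]
\end{lemma}

\begin{proof}
Fix $f\in C_c^\infty(D_N)$ with $\int f^2=1$. Let $Z$ be a centered Gaussian vector with covariance $\Sigma$, and let $u$ be smooth and bounded, with bounded derivatives and $\inf u>0$. The function $v_t(x):=\log\E u(x+\sqrt tZ)$ satisfies
\[
\partial_tv_t=\tfrac12\operatorname{div}(\Sigma\nabla v_t)+\tfrac12\langle\Sigma\nabla v_t,\nabla v_t\rangle.
\]
Therefore
\[
\frac{d}{dt}\int f^2v_t=\int\Big(\tfrac12f^2\langle\Sigma\nabla v_t,\nabla v_t\rangle-f\langle\Sigma\nabla v_t,\nabla f\rangle\Big)\ge-\frac12\int\langle\Sigma\nabla f,\nabla f\rangle,
\]
and so
\begin{equation}\label{e.DV}
\int f^2\log\E u(\cdot+Z)\ge\int f^2\log u-\frac12\int\langle\Sigma\nabla f,\nabla f\rangle.
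\end{equation}

Let $\eta\in(0,1)$, and let $w$ be a smooth function with values in $[\eta,1]$, equal to $1$ on the support of $f$ and to $\eta$ outside $D_N$. Define $u_p:=1$ and $u_{i-1}(x):=\E(wu_i)(x+Z_i)$. Apply \eqref{e.DV} to each $wu_i$ and sum. Since $f^2\log w=0$,
\[
\log\sup u_0\ge\int f^2\log u_0\ge-\frac T2\int|\nabla f|^2.
\]
On the other hand, by Anderson's inequality,
\[
u_0(x)=\E\prod_{i\le p}w(x+Z_1+\dots+Z_i)\le\eta+\Prob\left(Z_1+\dots+Z_i\in\overline{D_N}\text{ for all }i\le p\right).
\]
Let $\eta\to0$ and optimize over $f$.
\end{proof}

We now share the radius among $n$ scales.

\begin{proposition}\label{p.upper}
Let $\mu$ be a probability measure on $\R^2$. If $L>6$ and the integers $N\ge2$, $n\ge1$ satisfy $N^n\ge L^2\eps^{-2}$, then
\[
\varphi_{W_\mu}(\eps)\le\Big(1-\frac6L\Big)^{-2}\frac{n^3\lambda_N}{\eps^2}+N^n.
\]
\end{proposition}

\begin{proof}
Let $G$ be the distribution function of the second marginal of $\mu$, and $G^{-1}$ its quantile function. There is a pair $(\xi,U)$, with $U$ uniform on $(0,1)$, such that $(\xi,G^{-1}(U))$ has law $\mu$. If $\nu$ is the law of $(\xi,U)$, then $W_\mu$ has the law of $(s,t)\mapsto W_\nu(s,G(t))$, and so $\varphi_{W_\mu}\le\varphi_{W_\nu}$. We may therefore assume that the second marginal of $\mu$ is uniform on $(0,1)$. It then suffices to take $t\in[0,1)$ in the norm.

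For an $N$-adic interval $I=[a,a+N^{-i})\subset[0,1)$ of generation $i<n$, put
\[
Y_I:=\sup_{s\in\Q}\max_{0\le j<N}\left|W_\mu(s,a+jN^{-i-1})-W_\mu(s,a)\right|.
\]
For $I$ of generation $n$, put $Y_I:=\sup|W_\mu(s,t)-W_\mu(s,a)|$, the supremum being over rational $s$ and rational $t\in I$. Expanding $t$ in base $N$, we get
\[
\Vert W_\mu\Vert\le\sum_{i=0}^n\ \max_{I\text{ of generation }i}Y_I.
\]

Let $r:=(1-6/L)\eps/n$, and let $I$ have generation $i<n$. Consider the process $x(s)$ in $\R^{N-1}$ with coordinates
\[
x_j(s):=\frac{\sqrt N}{r}\left(W_\mu(s,a+jN^{-i-1})-W_\mu(s,a+(j-1)N^{-i-1})\right).
\]
It has independent Gaussian increments, and its covariance at $s=+\infty$ is $N^{-i}r^{-2}$ times the identity. Also $Y_I\le r$ if and only if $x(s)\in\overline{D_N}$ for all rational $s$. Lemma \ref{l.survival}, applied to increasing finite sets of times, gives
\[
\Prob(Y_I\le r)\ge\exp\left(-\lambda_NN^{-i}r^{-2}\right).
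\]
If $I$ has generation $n$, then \eqref{e.doob} for the restriction of $\mu$ to $\R\times I$ gives
\[
\Prob\big(Y_I\le6N^{-n/2}\big)\ge1-\tfrac{16}{36}\ge e^{-1}.
\]

When all these events occur, $\Vert W_\mu\Vert\le nr+6N^{-n/2}\le\eps$. There are $N^i$ intervals of generation $i$, so the correlation inequality yields $\varphi_{W_\mu}(\eps)\le n\lambda_Nr^{-2}+N^n$.
\end{proof}

\subsection{Lower bounds for the eigenvalues}
When we separate scales, the finer ones will enter as shifts in the potential $V$. We first show that shifts cannot lower the energy. For $a=(a_j)_{0\le j<M}$ and $b=(b_j)_{0\le j<M}$, with averages $\bar a$ and $\bar b$, define on $\Pi_M$
\[
V_{a,b}(y):=\frac12\Big(\max_j\big(a_j+S_j^M(y)\big)+\max_j\big(b_j-S_j^M(y)\big)-\bar a-\bar b\Big).
\]

\begin{lemma}\label{l.shift}
For all $a,b\in\R^M$, $\beta>0$ and $g\in C_c^\infty(\Pi_M)$,
\[
\int\Big(\frac12|\nabla g|^2+\beta V_{a,b}\,g^2\Big)\ge\beta^{2/3}\Lambda_M\int g^2.
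\]
\end{lemma}

\begin{proof}
The potential $V_{a,b}$ is continuous and differs from the norm $V$ by a bounded function. Let $e(a,b)$ be the lowest eigenvalue of $-\frac12\Delta+\beta V_{a,b}$. We show that it is convex in $(a,b)$ by the argument of Brascamp and Lieb \cite{BrascampLieb}. By the Feynman--Kac formula, with a Brownian motion $\omega$ in $\Pi_M$,
\[
e(a,b)=-\lim_{t\to\infty}\frac1t\log\E\exp\Big(-\beta\int_0^tV_{a,b}(\omega_s)\,ds\Big).
\]
The function $V_{a,b}(y)$ is jointly convex in $(a,b,y)$, and marginals of log-concave functions are log-concave \cite{Prekopa}. Approximating the integral by Riemann sums, we see that the expectation is log-concave in $(a,b)$. Hence $e$ is convex.

Let $\theta$ be the cyclic shift of coordinates, $(\theta y)_j=y_{j+1}$. It is an isometry of $\Pi_M$, and $S^M_j(\theta y)=S^M_{j+1}(y)-S^M_1(y)$ with indices modulo $M$. Thus $V_{\theta a,\theta b}(\theta y)=V_{a,b}(y)$ and $e(\theta a,\theta b)=e(a,b)$. The average of the $M$ shifts of $(a,b)$ is a pair of constant vectors, for which the potential is $V$. By convexity $e(a,b)\ge e(0,0)$, and by scaling $e(0,0)=\beta^{2/3}\Lambda_M$.
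\end{proof}

\begin{proposition}\label{p.multiscale}
For all integers $k,M\ge2$ and $n\ge1$,
\[
\lambda_{(kM)^n}\ge\frac4{27}\Big(1-\frac1k\Big)n^3\Lambda_M^3.
\]
\end{proposition}

\begin{proof}
Let $N:=(kM)^n$. We add a free coordinate $x_0$ and work in $\R\times D_N\subset\R^N$. Divide $J_\ast:=\{0,\dots,N-1\}$ into $kM$ consecutive blocks of equal size, and repeat this until singletons are reached. A block $J$ has weight $w_J:=\#J/N$. If it is not a singleton, its children from left to right are $J_0,\dots,J_{kM-1}$. Sums over $J$ below run over blocks that are not singletons, $J_\ast$ included, so that $\sum_Jw_J=n$.

\emph{Step 1: splitting the constraint.} Define functions on $\R^N$ by
\[
m_{\{l\}}:=S_l^N,\qquad m_J:=\frac1k\sum_{i=0}^{k-1}\max_{0\le j<M}m_{J_{i+jk}}.
\]
By induction, $m_J$ depends only on $(S^N_l)_{l\in J}$ and is at most their maximum. If a constant is added to all of them, the same constant is added to $m_J$. Put
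\[
O_J(x):=\tfrac12\left(m_J(x)+m_J(-x)\right).
\]
This vanishes for singletons, and $O_{J_\ast}\le1$ on $\R\times D_N$.

For $0\le i<k$ let
\[
U_{J,i}(x):=V_{a,b}(0),\quad\text{where }a_j=m_{J_{i+jk}}(x),\quad b_j=m_{J_{i+jk}}(-x).
\]
Then $\frac1k\sum_iU_{J,i}$ equals $O_J$ minus the average of $O$ over the children of $J$. Multiplying by $w_J$ and summing, we obtain
\begin{equation}\label{e.telescope}
\sum_J\frac{w_J}{k}\sum_{i=0}^{k-1}U_{J,i}=O_{J_\ast}\le1\quad\text{on }\R\times D_N.
\end{equation}

\emph{Step 2: splitting the gradient.} Let $\mathcal H_J\subset\R^N$ consist of the vectors that are supported in $J$, are constant on each child of $J$, and have sum zero. These spaces are mutually orthogonal. Let $P_J$ be the orthogonal projection onto $\mathcal H_J$.

Fix $J$ and $i$. For $1\le j\le M$ let $G_j$ be the union of the $k-1$ children with indices strictly between $i+(j-1)k$ and $i+jk$, read modulo $kM$. These sets are disjoint, and each has $p:=(k-1)\#J/(kM)$ elements. Therefore
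\[
Ty:=p^{-1/2}\sum_{j=1}^My_j\mathbf 1_{G_j}
\]
is an isometry from $\Pi_M$ into $\mathcal H_J$. The vector $Ty$ vanishes on the children $J_{i+jk}$, and its coordinates over $G_j$ add up to $\sqrt p\,y_j$. Hence there is a number $z(y)$ such that for $0\le j<M$ and $l\in J_{i+jk}$,
\[
S_l^N(Ty)=z(y)+\sigma S_j^M(y),\qquad\sigma:=\sqrt{pM/N}=\sqrt{(1-1/k)w_J}.
\]
So replacing $x$ by $x+Ty$ adds $z(y)+\sigma S^M_j(y)$ to $a_j$ and subtracts it from $b_j$. With $a$ and $b$ evaluated at $x$, this gives
\[
U_{J,i}(x+Ty)=\sigma V_{a/\sigma,\,b/\sigma}(y).
\]

\emph{Step 3: summing over blocks.} Let $f\in C_c^\infty(\R\times D_N)$ with $\int f^2=1$, and let $\beta>0$. Apply Lemma \ref{l.shift}, with $\beta w_J\sigma$ in place of $\beta$, to $y\mapsto f(x+Ty)$, and integrate over $x\perp T\Pi_M$. We get
\[
\int\Big(\frac12|P_J\nabla f|^2+\beta w_JU_{J,i}f^2\Big)\ge\beta^{2/3}\Big(1-\frac1k\Big)^{1/3}w_J\Lambda_M.
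\]
Average over $i$ and sum over $J$. By orthogonality and \eqref{e.telescope},
\[
\frac12\int|\nabla f|^2+\beta\ge A\beta^{2/3},\qquad A:=\Big(1-\frac1k\Big)^{1/3}n\Lambda_M.
\]
The maximum of $A\beta^{2/3}-\beta$ over $\beta>0$ is $4A^3/27$.
\end{proof}

\subsection{Upper bounds for the eigenvalues}
The next lemma returns from $\Lambda_M$ to $\lambda_M$ by the localization method for Schr\"odinger operators, see \cite[Chapter 3]{CFKS}.

\begin{lemma}\label{l.localization}
For every $M\ge2$ we have $\lambda_M^{1/3}\le(4/27)^{1/3}\Lambda_M+4$.
\end{lemma}

\begin{proof}
Write $\mathcal E(g):=\int(\frac12|\nabla g|^2+Vg^2)$, and fix $g\in C_c^\infty(\Pi_M)$ with $\int g^2=1$. Let $\chi(z):=\cos(\pi z/2)$ for $|z|\le1$, and $\chi(z):=0$ otherwise. Then $\int\chi^2=1$, $\int\chi\chi'=0$ and $\int(\chi')^2=\pi^2/4$. The functions $p:=\max_jS_j^M$ and $q:=\min_jS_j^M$ are $1$-Lipschitz. So $g_{u,v}:=g\,\chi(p-u)\chi(q-v)$ satisfies
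\[
\iint\Vert g_{u,v}\Vert_2^2\,du\,dv=1,\qquad\iint\mathcal E(g_{u,v})\,du\,dv\le\mathcal E(g)+\frac{\pi^2}4.
\]
Hence for some $(u,v)$ we have $g_{u,v}\ne0$, and $h:=g_{u,v}/\Vert g_{u,v}\Vert_2$ satisfies $\mathcal E(h)\le\mathcal E(g)+\pi^2/4$.

Put $R:=(u-v)/2+2$. Where $h\ne0$ we have $V>R-3$ and $v-1<S_j^M<u+1$ for all $j$. In particular $R>0$. Define $f$ on $\R^M$ by
\[
f\big(y+zM^{-1/2}(1,\dots,1)\big):=h(y)\chi(z),\qquad y\in\Pi_M,\ z\in\R.
\]
Where $f\neq0$ we have $v-2<S_j^M<u+2$ for $1\le j\le M-1$. These inequalities define a translate of $RD_M\times\R$ along the first axis. Therefore
\[
\frac{\lambda_M}{R^2}\le\frac12\int|\nabla h|^2+\frac{\pi^2}8\le\mathcal E(g)+\frac{3\pi^2}8+3-R\le\mathcal E(g)+7-R.
\]
Since $\lambda_MR^{-2}+R\ge(27\lambda_M/4)^{1/3}$ and $7(4/27)^{1/3}<4$, the lemma follows by taking the infimum over $g$.
\end{proof}

\begin{proposition}\label{p.gaussian}
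With $\ell:=\log N$, as $N\to\infty$,
\[
\lambda_N\le\frac{\ell^3}{4\pi^2}-\frac{\ell^2\log\ell}{8\pi^2}+O(\ell^2).
\]
\end{proposition}

\begin{proof}
Let $d:=N-1$ and consider the orthonormal cosine basis of $\R^d$,
\[
v_0(i):=d^{-1/2},\qquad v_k(i):=\sqrt{2/d}\,\cos\big(\pi k(i-\tfrac12)/d\big),\quad1\le k<d.
\]
Put $\omega_k:=\max(k,1)$. Let $\xi$ be the centered Gaussian vector whose coordinates in this basis are independent with variances $\omega_k$. We have $|S_j^N(v_0)|\le1$ and
\[
S_j^N(v_k)=\frac{\sin(\pi jk/d)}{\sqrt{2Nd}\,\sin(\pi k/(2d))},\qquad1\le k<d.
\]
Use $\sin^{-2}t\le t^{-2}+1$ on $(0,\pi/2]$ and Young's inequality $\sum_{k=1}^mk^{-1}\cos kt\ge-1$. This gives
\[
\operatorname{Var}S_j^N(\xi)\le\frac32+\frac1{\pi^2}\sum_{k=1}^{d-1}\frac{1-\cos(2\pi jk/d)}{k}\le\frac{\ell}{\pi^2}+2=:\sigma^2.
\]
Set $S^\ast:=\max_j|S_j^N|$, $z:=\sqrt{2\ell-\log\ell}$ and $R:=\sigma z$. By the union bound,
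\[
\Prob\left(S^\ast(\xi)>R\right)\le N\sqrt{\frac2\pi}\,\frac{e^{-z^2/2}}{z}=\sqrt{\frac{2\ell}{\pi z^2}}\longrightarrow\frac1{\sqrt\pi}<\frac23.
\]

Let $g$ be the square root of the density of $\xi$. In the coordinates $y_k=\langle x,v_k\rangle$,
\[
-\frac{\Delta g}{g}=\frac14\sum_k\frac1{\omega_k}+Q,\qquad Q:=\frac14\sum_k\frac{1-y_k^2/\omega_k}{\omega_k}.
\]
Here $\sum_k\omega_k^{-1}\le\ell+2$ and $\E Q(\xi)^2=\frac18\sum_k\omega_k^{-2}\le1$. Let $\zeta:=\min(1,(R+1-S^\ast)_+)$, which is $1$-Lipschitz, and let $f:=\zeta g$. Then $f$ vanishes outside $(R+1)D_N$, and $\int f^2\ge1/3$ for large $N$. Integration by parts gives
\[
\int|\nabla f|^2=\int g^2|\nabla\zeta|^2-\int\zeta^2g\Delta g\le2+\frac{\ell+2}4\int f^2.
\]
Hence $\lambda_N\le(R+1)^2(\ell/8+4)$. It remains to note that
\[
(R+1)^2=\pi^{-2}(2\ell^2-\ell\log\ell)+O(\ell).\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{sec.5}

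\subsection{Small deviations for the Brownian sheet}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.bounds}]
\emph{Existence of the limit.} Fix $N\ge2$ and let $n$ be the smallest integer with $N^n\ge L^2\eps^{-2}$. As $\eps\to0$ we have $n\sim2L/\log N$ and $N^n\le NL^2\eps^{-2}$. Proposition \ref{p.upper} gives $\kappa_+(W_\mu)\le8\lambda_N/(\log N)^3$ for every probability measure $\mu$. Taking the infimum over $N$ and rescaling, we get for every finite measure $\mu$
\begin{equation}\label{e.universal}
\kappa_+(W_\mu)\le\kappa\,\mu(\R^2).
\end{equation}
In particular $\kappa_+(W)\le\kappa$.

For the converse take $N:=\lfloor\eps^{-2}/L\rfloor$ in Proposition \ref{p.lower}. Then $\log N=2L+O(\log L)$, and $\lambda_N\ge\frac\kappa8(\log N)^3$ by the definition of $\kappa$. Hence
\begin{equation}\label{e.lower.rate}
\eps^2\varphi_W(\eps)\ge\Big(1-\frac1L\Big)\frac\kappa8(\log N)^3=\kappa L^3+O(L^2\log L).
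\end{equation}
Thus $\eps^2L^{-3}\varphi_W(\eps)\to\kappa$.

\emph{Bounds on $\kappa$.} Given a large $N$, apply Proposition \ref{p.lower} with $\eps:=(N\log N)^{-1/2}$. Then $L\sim\frac12\log N$ and $\lambda_N\le(1+o(1))\eps^2\varphi_W(\eps)$. Together with the definition of $\kappa$, this shows that $8\lambda_N/(\log N)^3\to\kappa$. Letting $n\to\infty$ in Proposition \ref{p.multiscale}, we obtain
\begin{equation}\label{e.kappa.lower}
\kappa\ge\frac{32}{27}\Big(1-\frac1k\Big)\frac{\Lambda_M^3}{(\log(kM))^3},\qquad k,M\ge2.
\end{equation}
With Lemma \ref{l.localization} this gives the first inequality in \eqref{e.twosided}. The second holds by definition. By Proposition \ref{p.gaussian}, for every sufficiently large $N$,
\[
\kappa\le\frac{8\lambda_N}{(\log N)^3}<\frac2{\pi^2}.
\]

For the numerical lower bound take $M=4$ and $k=2$. Consider the set of $(s_1,s_2,s_3)$ for which $\{0,s_1,s_2,s_3\}$ has diameter at most $2$. Splitting it according to which of the four numbers is smallest, we find that its volume is $4\cdot2^3$. The map $(S_1^4,S_2^4,S_3^4):\Pi_4\to\R^3$ divides volumes by $16$. So $\{V\le1\}$ has volume $512$, the volume of a Euclidean ball of radius $\rho:=(384/\pi)^{1/3}$.

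By Schwarz symmetrization \cite{LiebLoss}, $\Lambda_4$ is at least the lowest eigenvalue of $-\frac12\Delta+|y|/\rho$ in $\R^3$. The radial equation is Airy's equation, and this eigenvalue is $\alpha(2\rho^2)^{-1/3}$, where $-\alpha=-2.3381\ldots$ is the first zero of the Airy function. By \eqref{e.kappa.lower},
\[
\kappa\ge\frac{8\alpha^3}{27\rho^2(\log8)^3}>0.017.
\]

\emph{The error term.} With $k:=\lceil\log N\rceil$, the inequalities \eqref{e.twosided} give
\[
\lambda_N^{1/3}=\tfrac12\kappa^{1/3}\log N+O(\log\log N).
\]
Apply Proposition \ref{p.upper} with $n=1$ and $N:=\lceil L^2\eps^{-2}\rceil$. Since $\log N=2L+O(\log L)$,
\[
\eps^2\varphi_W(\eps)\le\Big(1-\frac6L\Big)^{-2}\lambda_N+O(L^2)=\kappa L^3+O(L^2\log L).
\]
This and \eqref{e.lower.rate} complete the proof.
\end{proof}

\subsection{General control measures}

\begin{proof}[Proof of Theorem \ref{t.general}]
The norm of $W_\mu-B_\mu$ is the absolute value of a standard normal variable, so $\kappa_+(W_\mu-B_\mu)=0$. By \eqref{e.perturb} it suffices to treat $W_\mu$, for which the upper bound is \eqref{e.universal}.

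For an integrable $h\ge0$ write $W_h$ for the sheet with control measure $h\,dx$. Now let $h$ be the density of the absolutely continuous part of $\mu$. Then $W_\mu$ is the sum of $W_h$ and an independent field, so $\kappa_-(W_\mu)\ge\kappa_-(W_h)$ by Anderson's inequality. We have to show that $\kappa_-(W_h)\ge\kappa\int h$.

First let $h'$ be a step function, equal to a positive constant on each of finitely many cells $Q_1,\dots,Q_p$ of a square grid and to zero elsewhere. Order the cells lexicographically, and put $m_i:=\int_{Q_i}h'$. For $(s,t)\in Q_i=(a,a']\times(b,b']$, the value $W_{h'}(s,t)$ is the sum of $W_{h'}((a,s]\times(b,t])$ and a term determined by the noise in $Q_1,\dots,Q_{i-1}$. The first summand is independent of that noise, and its uniform norm over $Q_i$ has the law of $\sqrt{m_i}\,\Vert W\Vert$. Conditioning successively and using Anderson's inequality, we obtain
\[
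\varphi_{W_{h'}}(\eps)\ge\sum_{i=1}^p\varphi_W\left(\eps/\sqrt{m_i}\right).
\]
By Theorem \ref{t.main}, $\kappa_-(W_{h'})\ge\kappa\int h'$.

Given $\eta>0$, choose such a step function with $\int(\sqrt{h'}-\sqrt h)^2\le\eta$. Realize $W_h$ and $W_{h'}$ by integrating $\sqrt h$ and $\sqrt{h'}$ against the same standard white noise. Their difference is a sheet whose control measure has mass at most $\eta$. By \eqref{e.perturb} and \eqref{e.universal},
\[
(1+\delta)^{-2}\kappa\int h'\le\kappa_-(W_h)+\delta^{-2}\kappa\eta.
\]
Let $\eta\to0$, so that $\int h'\to\int h$, and then let $\delta\to0$.
\end{proof}

\subsection{Chung's law of iterated logarithm}
The Borel--Cantelli arguments below follow the classical scheme, as in \cite[Section 5]{CG}. For $\eps=r\psi(T)$ with $r>0$ fixed, $L\sim\frac12\log\log\log T$. So Theorems \ref{t.main} and \ref{t.general} give
\begin{equation}\label{e.logT}
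\Prob\left(\Vert X\Vert\le r\psi(T)\right)=(\log T)^{-c^2/r^2+o(1)},\qquad T\to\infty,
\end{equation}
for $X=W$, and for $X=B_\mu$ when $\mu$ has a density.

\begin{proof}[Proof of \eqref{e.chung.sheet}]
Let $r<c$ and $T_k:=q^k$ with $q>1$. By scaling, \eqref{e.logT} and the Borel--Cantelli lemma, a.s. $W^\ast_{T_k}>rT_k\psi(T_k)$ for all large $k$. Since $W_T^\ast$ is nondecreasing and $\psi$ is slowly varying, the lower limit is at least $r/q$. Let $r\to c$ and $q\to1$.

Now let $r>c$ and $T_k:=k^k$. On $[0,T_k]^2$ put
\[
W^{(k)}(s,t):=W(s,t)-W(s\wedge T_{k-1},t\wedge T_{k-1}).
\]
This field depends only on the white noise in $[0,T_k]^2\setminus[0,T_{k-1}]^2$. So the fields $W^{(k)}$ are independent, and $W^{(k)}$ is independent of $W-W^{(k)}$. By Anderson's inequality,
\[
\Prob\big(\max|W^{(k)}|\le rT_k\psi(T_k)\big)\ge\Prob\left(\Vert W\Vert\le r\psi(T_k)\right)=k^{-c^2/r^2+o(1)}.
\]
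The series diverges, so a.s. infinitely many of these events occur. Moreover $|W-W^{(k)}|\le W^\ast_{T_{k-1}}$, and for $\delta>0$
\[
\Prob\big(W^\ast_{T_{k-1}}>\delta T_k\psi(T_k)\big)\le\frac{\E\Vert W\Vert^2}{\delta^2k^2\psi(T_k)^2}=O\Big(\frac{\log k}{k^2}\Big),
\]
which is summable. Hence the lower limit is at most $r+\delta$ a.s. Let $r\to c$ and $\delta\to0$.
\end{proof}

Let $\mu$ be the law with distribution function $F$, and put $U_n:=n(F_n-F)$. We use two known facts. Kiefer's inequality \cite{Kiefer} gives a constant $C$ such that
\begin{equation}\label{e.kiefer}
\Prob\left(\Vert U_n\Vert>x\sqrt n\right)\le Ce^{-x^2},\qquad n\ge1,\ x>0.
\end{equation}
Quadrants form a Vapnik--Chervonenkis class, so by \cite[Proposition 1]{BerthetMason} there are $\gamma,C>0$ such that, for each $n$, the fields $U_n$ and $B_\mu$ can be coupled with
\begin{equation}\label{e.coupling}
\Prob\big(\Vert n^{-1/2}U_n-B_\mu\Vert>Cn^{-\gamma}\big)\le Cn^{-\gamma}.
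\end{equation}

\begin{proof}[Proof of \eqref{e.chung.emp}]
Put $a(n):=\sqrt n\,\psi(n)$. By \eqref{e.logT} and \eqref{e.coupling}, for every $r>0$,
\begin{equation}\label{e.logn}
\Prob\left(\Vert U_n\Vert\le ra(n)\right)=(\log n)^{-c^2/r^2+o(1)}.
\end{equation}

Let $r<c$, choose $\beta\in(r^2/c^2,1)$, and set $n_k:=\lfloor\exp(k^\beta)\rfloor$. By \eqref{e.logn}, a.s. $\Vert U_{n_k}\Vert>ra(n_k)$ for all large $k$. For $n\ge n_k$ the sequence $\Vert U_n-U_{n_k}\Vert$ is a submartingale, and \eqref{e.kiefer} gives $\E\Vert U_m\Vert^{2p}\le C_pm^p$ for $p\ge1$. By Doob's inequality, for $\delta>0$,
\[
\Prob\Big(\max_{n_k\le n\le n_{k+1}}\Vert U_n-U_{n_k}\Vert>\delta a(n_k)\Big)\le C_p\Big(\frac{n_{k+1}-n_k}{\delta^2a(n_k)^2}\Big)^p=O\big((k^{\beta-1}\log k)^p\big).
\]
This is summable when $p(1-\beta)>1$. Since $a(n)\sim a(n_k)$ uniformly for $n_k\le n\le n_{k+1}$, the lower limit is at least $r-\delta$ a.s.

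Now let $r>c$, $n_k:=k^k$ and $d_k:=n_k-n_{k-1}$. The increments $U_{n_k}-U_{n_{k-1}}$ are independent and distributed as $U_{d_k}$. By \eqref{e.logn}, a.s. their norms are at most $ra(d_k)$ infinitely often, and $a(d_k)\sim a(n_k)$. By \eqref{e.kiefer},
\[
\Prob\left(\Vert U_{n_{k-1}}\Vert>\delta a(n_k)\right)\le C\exp\left(-\delta^2k\psi(n_k)^2\right),
\]
which is summable. So the lower limit is at most $r+\delta$ a.s. In both bounds let $r\to c$ and $\delta\to0$.
\end{proof}

\subsection{Small deviations for fractional sheets}
Without the Markov property there is no eigenvalue problem. Instead we share the radius between vertical strips, horizontal strips and a lattice. Write $X:=W^H$. The covariance shows that $X(as,bt)$ has the law of $(ab)^HX(s,t)$, and that both $X(a+s,t)-X(a,t)$ and $X(s,b+t)-X(s,b)$ have the law of $X(s,t)$, as fields. For $A,r>0$ put
\[
\Phi(A,r):=A^{-1}\varphi_X\left(rA^{-H}\right).
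\]
This is finite, because a centered Gaussian measure on $C([0,1]^2)$ charges every ball centered at the origin. The probability that $|X|\le r$ on a rectangle $[0,a]\times[0,b]$ of area $A$ is $\exp(-A\Phi(A,r))$. Note that $A\Phi(A,r)$ is nondecreasing in $A$ and nonincreasing in $r$.

\begin{lemma}\label{l.subadditive}
For positive integers $N_1,N_2$ and $r_1,r_2>0$,
\[
\Phi(N_1N_2,r_1+r_2+1)\le\Phi(N_1,r_1)+\Phi(N_2,r_2)+2.
\]
\end{lemma}

\begin{proof}
Let $p:=N_1N_2$. Add independent standard normal variables to the values $X(i,j)$, $1\le i\le N_1$, $1\le j\le N_2$, and call the resulting vector $Y$. Its covariance $\Gamma$ is at least the identity. Set $Y=0$ on the axes. The differences
\[
Y(i,j)-Y(i-1,j)-Y(i,j-1)+Y(i-1,j-1)
\]
have variances at most $5$, and they are obtained from $Y$ by a linear map of determinant one. By Hadamard's inequality $\det\Gamma\le5^p$. So the density of $Y$ is at least $(10\pi e)^{-p/2}$ on $[-1,1]^p$, and by Anderson's inequality
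\[
\Prob\left(|X(i,j)|\le1\text{ for all }i\le N_1,\ j\le N_2\right)\ge2^p(10\pi e)^{-p/2}\ge e^{-2p}.
\]

For $(s,t)\in[i,i+1]\times[j,j+1]\subset[0,N_1]\times[0,N_2]$ write
\[
X(s,t)=X(i,j)+\big(X(s,t)-X(i,t)\big)+\big(X(i,t)-X(i,j)\big).
\]
On each of the $N_1$ strips $[i,i+1]\times[0,N_2]$ we require $|X(s,t)-X(i,t)|\le r_2$, which has probability $\exp(-N_2\Phi(N_2,r_2))$. On each of the $N_2$ strips $[0,N_1]\times[j,j+1]$ we require $|X(s,t)-X(s,j)|\le r_1$, which has probability $\exp(-N_1\Phi(N_1,r_1))$. Together with the event on the lattice, these imply $|X|\le r_1+r_2+1$ on the whole rectangle. The correlation inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fractional}]
Let $c_-$ and $c_+$ be the lower and upper limits of $\eps^{1/H}L^{-1-1/H}\varphi_X(\eps)$. Belinsky and Linde \cite{BelinskyLinde} proved that $0<c_-\le c_+<\infty$, so it remains to show that $c_+\le c_-$. For $a>0$ substitute $\eps=aA^{-H}\log A$. Then $L\sim H\log A$, and the lower and upper limits of $\Phi(A,a\log A)/\log A$ as $A\to\infty$ are
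\begin{equation}\label{e.substitution}
H^{1+1/H}a^{-1/H}c_-\quad\text{and}\quad H^{1+1/H}a^{-1/H}c_+.
\end{equation}

Fix an integer $M\ge2$, and numbers $r>0$ and $a>(r+1)/\log M$. By Lemma \ref{l.subadditive} and induction, for all integers $n\ge0$ and $q\ge1$,
\[
\Phi\left(M^nq,\,n(r+1)+1\right)\le n\left(\Phi(M,r)+2\right)+\Phi(q,1).
\]
Fix a positive integer $q_0$. For large $A$ choose $n$ with $q_0M^n\le A<q_0M^{n+1}$, and put $q:=\lceil AM^{-n}\rceil\le q_0M$. Then $A\le M^nq\le(1+1/q_0)A$ and $a\log A\ge n(r+1)+1$. By monotonicity,
\[
\Phi(A,a\log A)\le\Big(1+\frac1{q_0}\Big)\,n\left(\Phi(M,r)+2\right)+O(1).
\]
Divide by $\log A$, and let first $A$ and then $q_0$ tend to infinity. By \eqref{e.substitution},
\begin{equation}\label{e.fekete}
H^{1+1/H}a^{-1/H}c_+\le\frac{\Phi(M,r)+2}{\log M}.
\end{equation}

Now fix $a>1$. By \eqref{e.substitution} there are $A_i\to\infty$ with
\[
\frac{\Phi(A_i,\log A_i)}{\log A_i}\longrightarrow H^{1+1/H}c_-.
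\]
For large $i$ we may use \eqref{e.fekete} with $M=\lfloor A_i\rfloor$ and $r=\log A_i$. Since $M\Phi(M,r)\le A_i\Phi(A_i,r)$, in the limit we get $a^{-1/H}c_+\le c_-$. Letting $a\to1$ finishes the proof.
\end{proof}

\end{document}
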